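\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title[Random points at the critical density]{Function recovery on manifolds\\ from random points at the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

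\begin{document}

\begin{abstract}
Let $M$ be a compact Riemannian manifold of dimension $d\ge2$. We prove that, for every $\eps>0$, the span of the first $N$ Laplace eigenfunctions can be recovered stably from $(1+\eps)N$ i.i.d.\ uniform points: the local Lebesgue constant exceeds $e^t$ only on a set of volume $O(e^{-ct^d})$. The threshold $N$ and the exponent $d$ are sharp, and the statement fails for $d=1$.

Krieg and Sonnleitner showed that random points are optimal for $L_q$-approximation in $H^s_p(M)$, $q<p$, up to an unspecified oversampling factor. We show that this factor tends to one as $s\to\infty$, even in comparison with arbitrary linear measurements, and that it equals one for analytic functions. On the torus and for large smoothness, random points beat every lattice for approximation but lose to lattices for integration. Both margins are expressed by the density of sphere packings.
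\end{abstract}

\maketitle

Let $M$ be a connected compact Riemannian manifold without boundary, of dimension $d\ge2$ and, for convenience, of volume one. Suppose that a function on $M$ is observed at the points $P_n=\{X_1,\dots,X_n\}$, where $X_1,X_2,\dots$ are independent and uniformly distributed. We ask how much is lost because the points could not be chosen.

For a normed space $F$ of continuous functions, a finite set $P\subset M$ and $1\le q\le\infty$, put
\[
e(P,F,L_q):=\inf_{\Phi}\ \sup_{\|f\|_F\le1}\|f-\Phi(f|_P)\|_q ,
\]
where $\Phi\colon\R^P\to L_q(M)$ is arbitrary. We write $e^{\rm lin}$ if $\Phi$ has to be linear, and $e(P,F,{\rm INT})$ for the corresponding error in computing $\int_Mf$. Our benchmark is the error $e_n^{\rm all}(F,L_q)$ obtained when $f|_P$ is replaced by the best possible $n$ continuous linear functionals of $f$.

Let $H^s_p=H^s_p(M)$ be the Sobolev space with norm $\|(I-\Delta)^{s/2}f\|_p$, where $1<p<\infty$ and $s>d/p$. Krieg and Sonnleitner \cite{KS21,KS24} characterized the order of $e(P,H^s_p,L_q)$ by a norm of the distance function of $P$. They deduced that $P_n$ attains the optimal order $n^{-s/d}$ if $q<p$, and that a logarithm is lost otherwise. So for $q<p$, one can replace $n$ optimal points by $Cn$ random ones. The factor $C$ is not determined by their method and might grow with $s$. For infinitely smooth functions, the method does not apply.

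\medskip

We show that the price of randomness disappears as the smoothness grows. This rests on a sampling theorem at the critical density. Let $0=\lambda_1<\lambda_2\le\dots$ be the eigenvalues of $\sqrt{-\Delta}$, with real orthonormal eigenfunctions $\varphi_k$, and let
\[
V_N:=\operatorname{span}\{\varphi_1,\dots,\varphi_N\}.
\]
Fix $K>0$ and put
\[
f^*_n(x):=\max_{j\le n}\frac{|f(X_j)|}{(1+n^{1/d}\dist(x,X_j))^{K}} .
\]
The \emph{local Lebesgue constant} $\Lambda(x)\in[1,\infty]$ is the smallest number such that
\begin{equation}\label{eq:Lambda}
|f(x)|\le\Lambda(x)\,f_n^*(x)\qquad\text{for all }f\in V_N .
\end{equation}
If $n<N$, a nonzero element of $V_N$ vanishes on $P_n$. Our main result says that any fixed percentage of additional points gives stability.

\begin{thm}\label{thm:main}
Let $d\ge2$ and $\eps,K>0$. There are constants $c,C>0$, depending only on $M$, $\eps$ and $K$, such that the following holds whenever $n\ge(1+\eps)N$. With probability at least $1-Cn^{-K}$,
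\[
\vol\{x\in M\colon\Lambda(x)>e^t\}\le Ce^{-ct^d}\quad\text{for all }t\ge0
\]
and
\[
\sup_{x\in M}\Lambda(x)\le\exp\big(C(\log n)^{1/d}\big).
\]
\end{thm}

Neither exponent can be improved, see Remark~\ref{rem:sharp}. Since $d\ge2$, all norms $\|\Lambda\|_r$ with $r<\infty$ are bounded independently of $n$. This has the following consequences, which fail on the circle, see Remark~\ref{rem:circle}. We write $E_N(f):=\inf_{g\in V_N}\|f-g\|_\infty$.

\begin{cor}\label{cor:ls}
Let $d\ge2$, $\eps>0$ and $n\ge(1+\eps)N$. The following holds with probability at least $1-Cn^{-2}$, with constants independent of $n$ and $N$.
\begin{enumerate}
\item[(a)] For $1\le q<p\le\infty$ and all $f\in V_N$,
\[
\|f\|_q\le C\Big(\frac1n\sum_{j=1}^n|f(X_j)|^p\Big)^{1/p},
\]
with the usual modification for $p=\infty$.
\item[(b)] The unweighted least squares fit $L_Nf\in V_N$ satisfies $\|f-L_Nf\|_q\le CE_N(f)$ for $1\le q<2$ and all $f\in C(M)$. Centered uncorrelated noise of variance $\sigma^2$ in the data changes the fit by a function whose mean square $L_2$-norm is at most $C\sigma^2$.
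\item[(c)] There is a linear operator $Af=\sum_jf(X_j)u_j$ with $\|f-Af\|_q\le CE_N(f)$ for all $q<\infty$ and $f\in C(M)$. The cubature formula $f\mapsto\int_MAf$ is exact on $V_N$, and the absolute values of its weights sum to at most $C$.
\end{enumerate}
\end{cor}

We return to the opening question. In the next theorem, the constants do not depend on the smoothness.

\begin{thm}\label{thm:sobolev}
Let $d\ge2$, $1\le q<p<\infty$ and $0<\eps<1$. There are $c,C>0$ such that, almost surely, for all large $n$ and simultaneously for all $s\ge d+1$,
\[
c\,\big((1+\eps)\lambda_n\big)^{-s}\le e_n^{\rm all}(H^s_p,L_q)\le e^{\rm lin}(P_n,H^s_p,L_q)\le C\,\big((1-\eps)\lambda_n\big)^{-s}.
\]
Consequently, there is $s_0$ such that, almost surely, for all large $n$ and all $s\ge s_0$,
\[
e^{\rm lin}(P_n,H^s_p,L_q)<e^{\rm all}_{\lfloor(1-\eps)n\rfloor}(H^s_p,L_q).
\]
\end{thm}

Thus, for sufficiently smooth functions, $n$ random function values are better than the best $0.99\,n$ linear measurements. The algorithm is the operator $A$ from Corollary~\ref{cor:ls}, which does not depend on $s$, $p$ or $q$.

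For infinite smoothness, the restriction on $q$ disappears. Given $a,\beta>0$, let $G$ be the Hilbert space with norm $\|\exp(a(-\Delta)^{\beta/2})f\|_2$. If $M$ is analytic, then $\beta<1$ gives Gevrey functions and $\beta=1$ gives analytic functions. For $\beta=2$, the reproducing kernel of $G$ is a heat kernel.

\begin{cor}\label{cor:analytic}
Let $d\ge2$ and $1\le q\le\infty$. Almost surely, as $n\to\infty$,
\[
\log e^{\rm lin}(P_n,G,L_q)\ \sim\ \log e_n^{\rm all}(G,L_q)\ \sim\ -a\lambda_n^\beta .
\]
For every $\eps>0$, unweighted least squares on $V_N$ with $N=\lfloor n/(1+\eps)\rfloor$ has worst case error at most $\exp(-(1-o(1))\,a\lambda_N^\beta)$.
\end{cor}

At this level of precision, a point set is no longer good just because it is evenly spread. Approximation and integration, which have the same order of error by \cite{KS21}, also behave differently. To see this, let $\T^d=\R^d/\Z^d$ and call a finite subgroup of $\T^d$ a \emph{lattice}. Let $\theta_d$ be the largest density of a lattice packing of balls in $\R^d$.

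\begin{thm}\label{thm:lattice}
Let $M=\T^d$ with $d\ge2$, let $1\le q<2$ and $0<\eps<1$. There is $s_0$ such that, almost surely, the following holds for all large $n$ and all $s\ge s_0$.
\begin{enumerate}
\item[(a)] Every lattice $\mathcal L$ with at most $(1-\eps)n/\theta_d$ points satisfies
\[
e(P_n,H^s_2,L_q)<e(\mathcal L,H^s_2,L_q).
\]
\item[(b)] Some lattice $\mathcal L$ with at most $(1+\eps)n/(2^d\theta_d)$ points satisfies
\[
e(\mathcal L,H^s_2,{\rm INT})<e(P_n,H^s_2,{\rm INT}).
\]
\end{enumerate}
\end{thm}

Recall that $\theta_d<1$ for $d\ge2$, that $\theta_d$ is exponentially small in $d$, and that $2^d\theta_d\ge2$, see \cite{CS99}. So for approximation, lattices need exponentially many times more points than a random sample, whereas for integration they need fewer.

\medskip

All of this is derived from a statement about Euclidean space. For compact $\Omega\subset\R^d$, let $\B(\Omega)$ be the space of bounded continuous functions whose Fourier transform, taken with the kernel $e^{-2\pi i\xi\cdot x}$, is supported in $\Omega$. Put $Q_T:=[-T/2,T/2)^d$.

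\begin{thm}\label{thm:poisson}
Let $d\ge2$ and $K>0$. Let $\X$ be a Poisson process of intensity one in $\R^d$, and let $\Omega$ be compact with Lebesgue measure $|\Omega|<1$. There is a random function $\Lambda_\X\ge1$ such that, almost surely,
\[
|f(x)|\le\Lambda_\X(x)\,\sup_{y\in\X}\frac{|f(y)|}{(1+|x-y|)^K}\qquad\text{for all }f\in\B(\Omega),\ x\in\R^d,
\]
and $\PP(\Lambda_\X(x)>e^t)\le Ce^{-ct^d}$ for all $x$ and $t\ge0$. Moreover, for $T\ge2$, with probability at least $1-CT^{-K}$,
\begin{equation}\label{eq:cube}
\begin{gathered}
|\{x\in Q_T\colon\Lambda_\X(x)>e^t\}|\le CT^de^{-ct^d}\quad\text{for all }t\ge0,\\
\sup_{Q_T}\Lambda_\X\le\exp\big(C(\log T)^{1/d}\big).
\end{gathered}
\end{equation}
\end{thm}

Here is how these results relate to earlier work. By Landau's theorem \cite{Lan67}, a set of stable sampling for the spectrum $\Omega$ has density at least $|\Omega|$; see \cite{OP12} for manifolds. Olevskii and Ulanovskii \cite{OU08} constructed sets that are stable for all compact spectra below this threshold. A Poisson process has arbitrarily large holes and is never a set of stable sampling, as shown by Bass and Gr\"ochenig \cite{BG10}. Theorem~\ref{thm:poisson} shows that it nevertheless reaches Landau's density for every compact spectrum, once the stability constant may depend on the location.

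In $N$-dimensional spaces, the standard results for i.i.d.\ points require $n\gtrsim N\log N$. See Bass and Gr\"ochenig \cite{BG04}, Cohen, Davenport and Leviatan \cite{CDL13}, Krieg and Ullrich \cite{KU21}, and the surveys \cite{KU26,SU23}. In Corollary~\ref{cor:analytic}, such results give only $\exp(-c(n/\log n)^{\beta/d})$. The logarithm can be removed by selecting a subset of the sample \cite{DKU23}. Selected points can even reach $n=(1+\eps)N$, by the method of Batson, Spielman and Srivastava \cite{BSS12}, see \cite{BSU23,CD24}. In random matrix theory, bounds at such aspect ratios are known for independent entries \cite{RV09} and for independent rows under a small ball condition \cite{Mou22}. That condition fails for $V_N$, which contains functions concentrated on a ball of radius $N^{-1/d}$. To our knowledge, stability at the threshold $n/N=1$ was not known for i.i.d.\ points on any manifold of dimension $d\ge2$.

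We do not treat exact interpolation ($n=N$), we do not track the dependence of the constants on $\eps$, and we do not determine the exact oversampling factor for a fixed $s$.

\medskip

The proof has three steps. First, on a torus of side $R$, the sampling operator has few small eigenvalues. This follows from a leave-one-out identity, a variance bound and analyticity. Second, a small additional batch of points pushes all eigenvalues above $e^{-\tau R}$, for any fixed $\tau>0$. Third, this loss is smaller than the error made by localizing a band-limited function to the torus, so that error can be absorbed.

Several ingredients are borrowed. The leave-one-out identity for leverage scores is classical, see \cite{Mou22}. The trace of a resolvent serves as a potential in \cite{BSS12}. Adding points in two rounds is the sprinkling technique of percolation theory. Lemma~\ref{lem:remez} is in the spirit of Kovrijkine \cite{Kov01}, and the use of a random scale at each location is inspired by the good cubes of \cite{KS24}.

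Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:torus} contains the first two steps. Theorems~\ref{thm:poisson} and~\ref{thm:main} are proved in Section~\ref{sec:proof}, and the results on worst case errors in Section~\ref{sec:error}.

\section{Preliminaries}\label{sec:prelim}

The constants $c,C>0$ may change from line to line. We write $e_\xi(x)=e^{2\pi i\xi\cdot x}$, and $\omega_d$ is the volume of the Euclidean unit ball.

\subsection{Eigenfunctions}

Weyl's law and its local form \cite{Hor68} give
\begin{equation}\label{eq:weyl}
\lambda_N\sim2\pi(N/\omega_d)^{1/d},\qquad\sum_{k\le N}\varphi_k(x)^2\le CN\quad(x\in M).
\end{equation}
Put $w_\lambda(x,y):=(1+\lambda\dist(x,y))^{-d-1}$. For $\lambda\ge1$ we have $\int_Mw_\lambda(x,y)\dd y\le C\lambda^{-d}$. By \cite[Theorem~3.4]{CKP12}, there is $m_0=m_0(d)$ such that
\begin{equation}\label{eq:kernel}
\Big|\sum_k\chi(\lambda_k/\lambda)\varphi_k(x)\varphi_k(y)\Big|\le C\|\chi\|_{C^{m_0}}\lambda^dw_\lambda(x,y)
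\end{equation}
for all $\lambda\ge1$ and all smooth $\chi$ supported in $[1,4]$.

The next lemma is the standard fact that $V_N$ is locally almost band-limited.

\begin{lemma}\label{lem:local}
Let $\eta>0$, and let $U$ be a coordinate patch, identified with a subset of $\R^d$, in which the Riemannian norm of covectors satisfies $|\xi|_x\ge|\xi|/(1+\eta)$. Let $\psi\in C_c^\infty(U)$ and $m>0$. For $N\ge2$ and $f\in V_N$, there is $g\in\B(\{\xi\colon2\pi|\xi|\le(1+\eta)^2\lambda_N\})$ with
\[
\|\psi f-g\|_{L_\infty(\R^d)}\le CN^{-m}\|f\|_\infty ,
\]
where $C$ is independent of $N$ and $f$.
\end{lemma}

\begin{proof}
Let $2\pi|\xi|>(1+\eta)^2\lambda_N$ and $k\le N$. On the support of $\psi$, the function $r(x)=|2\pi\xi|_x^2-\lambda_k^2$ is at least $c|\xi|^2$, and all its derivatives are $O(|\xi|^2)$. We have
\[
(-\Delta-\lambda_k^2)(be_{-\xi})=(rb+D_\xi b)\,e_{-\xi},
\]
where $D_\xi$ is a differential operator of second order whose coefficients, with all their derivatives, are $O(|\xi|)$. The left-hand side is orthogonal to $\varphi_k$. So for smooth $a$ supported in $\operatorname{supp}\psi$, the choice $b=a/r$ gives
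\[
\int_M\varphi_k\,a\,e_{-\xi}=-\int_M\varphi_k\,D_\xi(a/r)\,e_{-\xi},
\qquad\|D_\xi(a/r)\|_{C^l}\le C_l|\xi|^{-1}\|a\|_{C^{l+2}} .
\]
Iterating yields $|\widehat{\psi\varphi_k}(\xi)|\le C_l|\xi|^{-l}$ for every $l$. Hence $|\widehat{\psi f}(\xi)|\le C_l\sqrt N|\xi|^{-l}\|f\|_2$. Let $\hat g$ be the restriction of $\widehat{\psi f}$ to the ball in the statement. The claim follows by integrating over the complement of the ball, with $l$ large, and using \eqref{eq:weyl}.
\end{proof}

\subsection{Band-limited functions}

We use the Remez inequality of Brudnyi and Ganzburg \cite{BrG73}. If $Q\subset\R^d$ is a cube, $E\subset Q$ is measurable and $\pi$ is a polynomial of degree at most $m$, then
\[
\sup_Q|\pi|\le(4d|Q|/|E|)^m\sup_E|\pi| .
\]
The complex case follows from the real one by taking real parts of unimodular multiples.

\begin{lemma}\label{lem:remez}
For $\sigma\ge1$ and $0<\kappa<1$ there is $C_\kappa=C(d,\sigma,\kappa)$ with the following property. Let $f\in\B([-\sigma,\sigma]^d)$ with $\|f\|_\infty\le1$, and let $Q$ be a cube of side $L\ge1$ with $\sup_Q|f|\ge a>0$. Then
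\[
|f|\ge(ae^{-L})^{C_\kappa}
\]
on a subset of $Q$ of measure at least $(1-\kappa)|Q|$.
\end{lemma}

\begin{proof}
By Bernstein's inequality, the Taylor polynomial of $f$ of degree $m-1$ at the center of $Q$ differs from $f$ on $Q$ by at most $(\pi\sigma dL)^m/m!\le(\pi e\sigma dL/m)^m$. Put $B=4d/\kappa$. If $E\subset Q$ and $|E|\ge\kappa|Q|$, the Remez inequality gives
\[
a\le B^m\sup_E|f|+2B^m(\pi e\sigma dL/m)^m .
\]
For $m=\lceil2\pi e\sigma dBL+\log_2(4/a)\rceil$, the last term is at most $a/2$. Hence $\sup_E|f|\ge a/(2B^m)>(ae^{-L})^{C_\kappa}$ for a suitable $C_\kappa$. So the set where $|f|$ is below this bound has measure less than $\kappa|Q|$.
\end{proof}

\subsection{Poisson processes}

Let $\X$ be a Poisson process of intensity $\rho$ on a torus. We use the Mecke equation and the Poincar\'e inequality \cite[Theorems~4.1 and~18.7]{LP18}. For bounded measurable $H$ and $F$, they read
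\begin{align}
\E\sum_{y\in\X}H(y,\X)&=\rho\int\E\,H(y,\X\cup\{y\})\dd y,\label{eq:mecke}\\
\Var F(\X)&\le\rho\int\E\,|F(\X\cup\{y\})-F(\X)|^2\dd y.\label{eq:poincare}
\end{align}
We also use the usual coupling with i.i.d.\ points. Let $0<\eta<1$, and let $\nu$ be an independent Poisson variable with mean $(1-\eta)n$. Then $\{X_1,\dots,X_\nu\}$ is a Poisson process on $M$ of intensity $(1-\eta)n$, and it is contained in $P_n$ except with probability $e^{-cn}$.

\section{Random points on a large torus}\label{sec:torus}

We identify $Q_R$ with the torus $\R^d/R\Z^d$ and equip it with Lebesgue measure. Fix $\sigma\ge1$ and a nonempty frequency set
\[
\Gamma\subset R^{-1}\Z^d\cap[-\sigma,\sigma]^d\qquad\text{with}\qquad D:=\#\Gamma\le R^d .
\]
Let $\mathcal T\subset L_2(Q_R)$ be the complex span of $e_\xi$, $\xi\in\Gamma$. Its reproducing kernel $k_x$ satisfies $\|k_x\|_2^2=D/R^d\le1$, so $\|f\|_\infty\le\|f\|_2$ for $f\in\mathcal T$. For a finite set $X\subset Q_R$, define the operator $S_X$ on $\mathcal T$ by
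\[
S_X:=\sum_{y\in X}k_y\otimes k_y,\qquad\text{so that}\qquad\langle S_Xf,f\rangle=\sum_{y\in X}|f(y)|^2 .
\]
For $t>0$, put $G_t:=(I+tS_X)^{-1}$ and
\begin{equation}\label{eq:g}
g_t(x):=\langle G_tk_x,k_x\rangle=\max\Big\{|f(x)|^2\colon f\in\mathcal T,\ \|f\|_2^2+t\sum_{y\in X}|f(y)|^2\le1\Big\}.
\end{equation}
Then $\int_{Q_R}g_t=\tr G_t$.

By the Sherman--Morrison formula, adding a point $y$ to $X$ replaces $G_t$ by $G_t-u_y\otimes u_y$, where
\begin{equation}\label{eq:update}
u_y:=\Big(\frac{t}{1+tg_t(y)}\Big)^{1/2}G_tk_y,\qquad\|u_y\|_2^2\le\frac{tg_t(y)}{1+tg_t(y)}\le1 .
\end{equation}
The inequality holds because $G_t^2\le G_t$. Thus $g_t(x)$ decreases by $|u_y(x)|^2$, and the new value at $y$ is $g_t(y)/(1+tg_t(y))$. Moreover, $\log\det(I+tS_X)$ increases by $\log(1+tg_t(y))$.

The constants in this section do not depend on $R$ or $\Gamma$.

\subsection{There are few small eigenvalues}

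\begin{lemma}\label{lem:few}
For $\eps,\delta\in(0,1)$ there are $t\ge1$ and $R_0,c>0$ with the following property. Let $R\ge R_0$, let $\X$ be a Poisson process of intensity $\rho\le1$ on $Q_R$, and let $D\le(1-\eps)\rho R^d$. Then, with probability at least $1-e^{-cR^d}$, at most $\delta R^d$ eigenvalues of $S_\X$ are smaller than $1/t$.
\end{lemma}

\begin{proof}
We take $X=\X$ in the notation above. Since $\mathcal T$ is translation invariant, $g_t$ is a stationary random field. We have $\sum_{y\in\X}tg_t(y)=\tr(tS_\X G_t)\le D$. So \eqref{eq:mecke} and the update rule give, for every $t$,
\begin{equation}\label{eq:leverage}
\E\,\frac{tg_t(0)}{1+tg_t(0)}\le\frac{D}{\rho R^d}\le1-\eps .
\end{equation}
We will show that if $\E g_t(0)$ is not small, then $g_t(0)$ is bounded below with probability close to one. For large $t$, this contradicts \eqref{eq:leverage}.

Let $L\le R$ and $F:=\int_{Q_L}g_t$. Adding a point $y$ decreases $F$ by $\int_{Q_L}|u_y|^2\le1$. By stationarity, $\E|u_y(x)|^2=\E|u_0(x-y)|^2$. Hence \eqref{eq:poincare} and \eqref{eq:update} yield
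\[
\Var F\le\int_{Q_R}\int_{Q_L}\E|u_0(x-y)|^2\dd x\dd y=L^d\,\E\|u_0\|_2^2\le L^d .
\]
This bound does not depend on $t$. Now choose $\kappa=\eps/4$, then $L\ge1$ with $64\delta^{-2}L^{-d}\le\kappa$, and then
\[
b:=\big(\sqrt{\delta/8}\,e^{-L}\big)^{2C_\kappa},\qquad t:=\frac1{\kappa b},\qquad R_0\ge L .
\]

Suppose that $\E g_t(0)>\delta/4$. By Chebyshev's inequality, $F>\delta L^d/8$ with probability at least $1-\kappa$. On this event, $g_t(x_0)>\delta/8$ for some $x_0\in Q_L$. Let $f$ be a maximizer in \eqref{eq:g} at $x_0$. Then $\|f\|_\infty\le1$, and $g_t\ge|f|^2$ everywhere. By Lemma~\ref{lem:remez}, we have $g_t\ge b$ on a subset of $Q_L$ of measure at least $(1-\kappa)L^d$. Stationarity gives $\PP(g_t(0)\ge b)\ge(1-\kappa)^2$. So the left-hand side of \eqref{eq:leverage} is at least
\[
(1-\kappa)^2\frac{tb}{1+tb}\ge(1-\kappa)^3>1-\eps ,
\]
a contradiction. Therefore $\E\tr G_t=R^d\,\E g_t(0)\le\delta R^d/4$.

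By \eqref{eq:update}, adding a point decreases $\tr G_t$ by at most one. Hence the conditional expectation of $\tr G_t$ given $\nu=\#\X$ is a $1$-Lipschitz function of $\nu$. It therefore differs from $\E\tr G_t$ by at most $|\nu-\E\nu|+R^{d/2}$. The Poisson tail bound for $\nu$, together with McDiarmid's inequality given $\nu$, shows that $\tr G_t\le\delta R^d/2$ with probability at least $1-e^{-cR^d}$ if $R_0$ is large. Each eigenvalue of $S_\X$ below $1/t$ contributes more than $1/2$ to this trace.
\end{proof}

\subsection{There are no exponentially small eigenvalues}

\begin{prop}\label{pro:torus}
For $\eps\in(0,1)$ and $\tau>0$ there are $R_0,c>0$ with the following property. Let $R\ge R_0$, let $\X$ be a Poisson process of intensity one on $Q_R$, and let $D\le(1-\eps)R^d$. Then, with probability at least $1-e^{-cR^d}$, we have $\#\X\le2R^d$ and
\[
\sum_{y\in\X}|f(y)|^2\ge e^{-\tau R}\|f\|_2^2\qquad\text{for all }f\in\mathcal T .
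\]
\end{prop}

\begin{proof}
Throughout, $R$ is sufficiently large. Put $T:=e^{\tau R}$ and $\Psi(X):=\log\det(I+TS_X)$. Call $X$ \emph{bad} if $S_X$ has an eigenvalue below $1/T$. Subsets of bad sets are bad. With $C_{1/2}$ from Lemma~\ref{lem:remez}, put
\[
\gamma:=\min\{1,\tau/(8C_{1/2})\},\qquad\alpha:=\gamma^d/2,\qquad\delta:=\eps\alpha/32 .
\]

\emph{A random point is likely to increase $\Psi$ substantially if $X$ is bad.} Let $X$ be bad, and let $f$ be a unit eigenvector with eigenvalue below $1/T$. By \eqref{eq:g}, $g_T\ge|f|^2/2$. We have $R^{-d/2}\le\|f\|_\infty\le1$. Apply Lemma~\ref{lem:remez} to a cube of side $\gamma R$ around a maximum point of $|f|$. It gives
\[
|f|\ge(R^{-d/2}e^{-\gamma R})^{C_{1/2}}\ge e^{-\tau R/6}
\]
on a set of measure at least $\alpha R^d$. On this set, $Tg_T\ge e^{\tau R/2}$. So adding a uniform point to $X$ increases $\Psi$ by at least $\tau R/2$, with probability at least $\alpha$.

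\emph{There is little room for $\Psi$ to increase.} Write $\X=\X'\cup\X''$ with independent Poisson processes of intensities $1-\eps/2$ and $\eps/2$. Since $1-\eps\le(1-\eps/2)^2$, Lemma~\ref{lem:few} applies to $\X'$ and provides a constant $t$. Outside an event of probability $e^{-cR^d}$, at most $\delta R^d$ eigenvalues of $S_{\X'}$ are below $1/t$, and
\[
\#\X\le2R^d,\qquad\#\X''\ge\eps R^d/4 .
\]
In this case $\Psi(\X')\ge(D-\delta R^d)\log(T/t)$. Also $\tr S_\X\le2D$, so the inequality of arithmetic and geometric means gives $\Psi(\X)\le D\log(3T)$. Thus
\begin{equation}\label{eq:budget}
\Psi(\X)-\Psi(\X')\le R^d\log(3t)+\delta\tau R^{d+1}\le2\delta\tau R^{d+1}.
\end{equation}

\emph{Conclusion.} Condition on $\X'$ and $\#\X''$, and add the independent uniform points of $\X''$ one at a time. Call a step a success if it increases $\Psi$ by at least $\tau R/2$, or if the set before the step is not bad. Given the past, each step is a success with probability at least $\alpha$. By Chernoff's bound, there are more than $\eps\alpha R^d/8$ successes, except with probability $e^{-cR^d}$.

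If $\X$ is bad, then all intermediate sets are bad, so every success increases $\Psi$ by at least $\tau R/2$. By \eqref{eq:budget}, there are then at most $4\delta R^d=\eps\alpha R^d/8$ successes. Hence $\X$ is bad with probability at most $e^{-cR^d}$.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Euclidean space}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
Since $\Omega$ is compact, there are $\eta,\eps\in(0,1)$ with $|\Omega+[-2\eta,2\eta]^d|\le1-\eps$. For integers $R\ge1/\eta$, put
\[
\Gamma:=R^{-1}\Z^d\cap(\Omega+[-\eta,\eta]^d).
\]
The cubes of side $1/R$ centered at $\Gamma$ are disjoint, so $\#\Gamma\le(1-\eps)R^d$. Call $R$ \emph{good at} $z\in\Z^d$ if the conclusion of Proposition~\ref{pro:torus}, with $\tau=\eta/2$, holds for $(\X-z)\cap Q_R$. Let $R(z)$ be the smallest integer $R\ge R_0$ that is good at $z$, where $R_0$ is a large constant. Then
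\begin{equation}\label{eq:Rtail}
\PP(R(z)>r)\le Ce^{-cr^d}\qquad(r\ge0).
\end{equation}

\emph{Step 1: a local inequality.} For $f\in\B(\Omega)$, put
\[
F(x):=\sup_{v\in\R^d}|f(v)|(1+|x-v|)^{-K-1}<\infty .
\]
We claim that if $R\ge R_0$ is good at $z$, then
\begin{equation}\label{eq:local}
|f(x)|\le e^R\max_{y\in\X\cap(z+Q_R)}|f(y)|+\tfrac12F(x)\qquad\text{for }x\in z+Q_1 .
\end{equation}
We may take $z=0$. Let $m:=\lfloor\eta R/2\rfloor$ and
\[
\chi(v):=\prod_{i=1}^d\Big(\frac{\sin(2\pi\eta v_i/m)}{2\pi\eta v_i/m}\Big)^m .
\]
Then $\chi\in\B([-\eta,\eta]^d)$, $|\chi|\le\chi(0)=1$ and $|\chi(v)|\le(R/(4\pi|v|_\infty))^m$. The periodization
\[
h(y):=\sum_{k\in\Z^d}\chi(y+Rk-x)f(y+Rk)
\]
has its frequencies in $\Gamma$, so $h\in\mathcal T$. For $y\in Q_R$ and $k\neq0$, the norm $|y+Rk-x|_\infty$ lies between $R|k|_\infty/4$ and $2R|k|_\infty$. If $R_0$ is large, it follows that
\[
|h(y)-\chi(y-x)f(y)|\le F(x)\sum_{k\neq0}\frac{(1+2\sqrt d\,R|k|_\infty)^{K+1}}{(\pi|k|_\infty)^{m}}\le e^{-\eta R/2}F(x).
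\]
Since $R$ is good,
\[
|h(x)|\le\|h\|_2\le e^{\eta R/4}(2R^d)^{1/2}\max_{y\in\X\cap Q_R}|h(y)| .
\]
We combine the last two displays, using the first at $y=x$ and at the points of $\X\cap Q_R$. The resulting coefficient of $F(x)$ is $(1+e^{\eta R/4}(2R^d)^{1/2})e^{-\eta R/2}$, which is at most $1/2$ for large $R_0$. This proves \eqref{eq:local}.

\emph{Step 2: absorption.} Fix $x\in\R^d$. For each $v\in\R^d$, apply \eqref{eq:local} at $v$ with $R=R(z)$, where $v\in z+Q_1$. Multiply by $(1+|x-v|)^{-K-1}$ and take the supremum over $v$. The triangle inequality gives $F(v)(1+|x-v|)^{-K-1}\le F(x)$, so the last term can be moved to the left. For $y\in z+Q_{R(z)}$, we have
\[
1+|x-y|\le(1+|x-v|)(1+\sqrt d\,R(z)),
\]
and $(1+\sqrt d\,R(z))^K\le e^{R(z)}$ if $R_0$ is large. Since $|f(x)|\le F(x)$, we obtain the inequality of the theorem with
\[
\Lambda_\X(x):=C\sup_{z\in\Z^d}\frac{e^{2R(z)}}{1+|x-z|}.
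\]

\emph{Step 3: the size of $\Lambda_\X$.} Since $d\ge2$, the series $\sum_z\exp(-c\log^d(1+|x-z|))$ is bounded uniformly in $x$. So \eqref{eq:Rtail} and a union bound give $\PP(\Lambda_\X(x)>e^t)\le Ce^{-ct^d}$.

For \eqref{eq:cube}, we may assume that $T$ is large. Put $R_*:=\lceil(B\log T)^{1/d}\rceil$ with a large constant $B$. By \eqref{eq:Rtail}, with probability at least $1-CT^{-K}$,
\begin{equation}\label{eq:Rmax}
R(z)\le R_*\ \text{ for }z\in Q_{2T},\qquad e^{2R(z)}\le|z|_\infty\ \text{ for }z\notin Q_{2T}.
\end{equation}
In this case, the points $z\notin Q_{2T}$ contribute at most a constant to $\Lambda_\X$ on $Q_T$. The bound on $\sup_{Q_T}\Lambda_\X$ follows.

Let $Y_z:=\exp(aR(z)^d)\mathbf 1_{\{R(z)\le R_*\}}$, where $a>0$ is so small that $\E Y_z\le C$ and $Y_z\le T^{1/4}$. The variable $Y_z$ depends only on $\X\cap(z+Q_{R_*})$. So these variables are independent within each residue class modulo $R_*\Z^d$. Hoeffding's inequality, applied in each class, shows that $\sum_{z\in Q_{2T}}Y_z\le CT^d$ with probability at least $1-CT^{-K}$.

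Assume this and \eqref{eq:Rmax}, and let $t$ exceed a large constant. If $x\in Q_T$ and $\Lambda_\X(x)>e^t$, then $|x-z|\le Ce^{2R(z)}$ for some $z\in Q_{2T}$ with $R(z)>t/3$. The set of these $x$ has measure at most
\[
C\sum_{z\in Q_{2T},\,R(z)>t/3}e^{2dR(z)}\le Ce^{-ct^d}\sum_{z\in Q_{2T}}Y_z\le CT^de^{-ct^d}.
\]
For bounded $t$, the estimate is trivial.
\end{proof}

\subsection{Manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large and that $N=\lfloor n/(1+\eps)\rfloor$. Choose $\eta\in(0,1)$ with
\[
(1+\eta)^{2d}<(1-\eta)^2(1+\eps),
\]
and put $T:=((1-\eta)^2n)^{1/d}$. By \eqref{eq:weyl}, there is a fixed ball $\Omega$ with $|\Omega|<1$ that contains $\{\xi\colon2\pi T|\xi|\le(1+\eta)^2\lambda_N\}$ for all large $n$.

Cover $M$ by finitely many normal coordinate balls $U_i$, identified with subsets of $Q_1$. Take them so small that the hypothesis of Lemma~\ref{lem:local} holds, the volume density lies in $[1-\eta,2]$, and $\dist(x,y)\le2|x-y|$ in $U_i$. Choose $\psi_i\in C_c^\infty(U_i)$ with $0\le\psi_i\le1$ such that the sets $\{\psi_i=1\}$ cover $M$.

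Fix $i$. With $\nu$ as in Section~\ref{sec:prelim}, the dilated points $TX_j$ with $j\le\nu$ and $X_j\in U_i$ form a Poisson process on $TU_i$ of intensity at least one. We thin it to intensity one and add independent points outside $TU_i$. This gives a Poisson process $\X_i$ of intensity one on $\R^d$. Except with probability $e^{-cn}$, each of its points in $TU_i$ is a dilated point of $P_n$. Apply Theorem~\ref{thm:poisson} with $dK$ in place of $K$. With probability at least $1-Cn^{-K}$, the bounds \eqref{eq:cube} then hold for all the functions $\Lambda_i:=\Lambda_{\X_i}$.

Let $f\in V_N$. By Lemma~\ref{lem:local}, the function $(\psi_if)(\cdot/T)$ is uniformly within $Cn^{-K-2}\|f\|_\infty$ of an element of $\B(\Omega)$, and it vanishes outside $TU_i$. So Theorem~\ref{thm:poisson} gives
\begin{equation}\label{eq:transfer}
|f(x)|\le C\Lambda_i(Tx)\big(f_n^*(x)+n^{-K-2}\|f\|_\infty\big)\qquad\text{if }\psi_i(x)=1 .
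\end{equation}
By \eqref{eq:cube}, we have $\Lambda_i(Tx)\le n$. Applying \eqref{eq:transfer} at a maximum point of $|f|$ yields
\[
\|f\|_\infty\le Cn\max_j|f(X_j)|\le Cn^{1+K/d}f_n^*(x)\qquad\text{for every }x\in M .
\]
So the last term in \eqref{eq:transfer} is at most $f_n^*(x)$. Hence $\Lambda(x)\le C\Lambda_i(Tx)$ wherever $\psi_i(x)=1$, and the theorem follows from \eqref{eq:cube}.
\end{proof}

\subsection{Consequences and sharpness}

From now on $K=d+1$. On the event of Theorem~\ref{thm:main}, we have $\|\Lambda\|_r\le C_r$ for every $r<\infty$.

\begin{proof}[Proof of Corollary~\ref{cor:ls}]
(a) For $p<\infty$, bounding the maximum by a sum gives $\|f_n^*\|_p^p\le Cn^{-1}\sum_j|f(X_j)|^p$. The case $p=\infty$ is trivial. Now apply H\"older's inequality to \eqref{eq:Lambda}.

(b) The fit is unique by (a). Write it as $L_Ny=\sum_jy_j\ell_j$ for data $y\in\R^n$. Its vector of sample values is an orthogonal projection of $y$. So (a) with $p=2$ gives $\|L_N(f-g)\|_q\le C\|f-g\|_\infty$, and $L_Ng=g$ for $g\in V_N$. This proves the first claim. Likewise, \eqref{eq:Lambda} gives
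\begin{equation}\label{eq:lsq}
|L_Ny(x)|\le\Lambda(x)|y|_2 .
\end{equation}
Thus $\sum_j\ell_j(x)^2\le\Lambda(x)^2$, and the mean square effect of the noise is at most $\sigma^2\|\Lambda\|_2^2$.

(c) Fix $x_0\in M$. By \eqref{eq:Lambda} and the Hahn--Banach theorem, there are numbers $a_j$ with $f(x_0)=\sum_ja_jf(X_j)$ for all $f\in V_N$ and
\[
\sum_j|a_j|(1+n^{1/d}\dist(x_0,X_j))^K\le\Lambda(x_0).
\]
The functions $a_j+\ell_j(x)-\ell_j(x_0)$ reproduce $f(x)$ for $f\in V_N$. Since $\Lambda$ is continuous, they satisfy the same bound with $2\Lambda(x)$ for $x$ near $x_0$. A partition of unity now gives continuous functions $u_j$ such that $Af=\sum_jf(X_j)u_j$ satisfies
\begin{equation}\label{eq:A}
Af=f\quad(f\in V_N),\qquad|Af|\le2\Lambda f_n^*\quad(f\in C(M)).
\end{equation}
In particular $\sum_j|u_j|\le2\Lambda$, which implies both claims.
\end{proof}

\begin{rem}\label{rem:sharp}
The exponents in Theorem~\ref{thm:main} are sharp. Let $M=\T^d$, $N\ge n/2$ and $1\le t\le n^{1/d}/4$. Suppose that the cube $|x-x_0|_\infty<tn^{-1/d}$ contains no sample point, say with $x_0=0$. Take an odd integer $l$ between $2n^{1/d}/t$ and $3n^{1/d}/t$, and let $m=\lfloor ct\rfloor$ with a small $c>0$. Then
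\[
f(x)=\prod_{i=1}^d\Big(\frac{\sin\pi lx_i}{l\sin\pi x_i}\Big)^m
\]
lies in $V_N$, equals one at $x_0$, and is at most $4^{-m}$ in modulus on $P_n$. So $\Lambda(x_0)\ge4^m$. A given cube of this size is empty with probability at least $e^{-Ct^d}$. With high probability, there is an empty cube with $t\asymp(\log n)^{1/d}$.
\end{rem}

\begin{rem}\label{rem:circle}
Let $M=\T^1$, $N=2k+1$ and $n=\lceil(1+\eps)N\rceil$. The largest gap of $P_n$ has length $l\sim(\log n)/n$ in probability, and we may center it at zero. With the Chebyshev polynomial $T_{2k}$, the function $f(x)=T_{2k}(\cos(\pi x)/\cos(\pi l/2))$ lies in $V_N$ and is bounded by one on $P_n$. However,
\[
N\|f\|_1\ge f(0)\ge\tfrac12e^{\pi kl}=n^{\pi/(2+2\eps)+o(1)} .
\]
So if $1+\eps<\pi/2$, Corollary~\ref{cor:ls}(a) fails on the circle for all $p$ and $q$.
\end{rem}

\section{The worst case error}\label{sec:error}

For fixed $\eps$, the Borel--Cantelli lemma shows that the event of Theorem~\ref{thm:main} with $N=\lfloor n/(1+\eps)\rfloor$ occurs almost surely for all large $n$. In this section, all constants are independent of $s$.

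\subsection{The upper bound}

We prove the last inequality in the first display of Theorem~\ref{thm:sobolev}. By \eqref{eq:weyl}, we can choose $\eta\in(0,1)$ such that
\[
N:=\lfloor n/(1+\eta)\rfloor\qquad\text{and}\qquad\lambda:=\lambda_N/(1+\eta)
\]
satisfy $\lambda\ge(1-\eps/2)\lambda_n$ for large $n$. Let $A$ be the operator from \eqref{eq:A}. Take a smooth function $\phi$ on $[0,\infty)$ with $\phi=1$ on $[0,1]$ and $\phi=0$ on $[1+\eta,\infty)$, and put $\zeta(v):=\phi(v/2)-\phi(v)$.

Let $f\in H^s_p$ and $u=(I-\Delta)^{s/2}f$ with $\|u\|_p\le1$. Then $g:=\phi(\sqrt{-\Delta}/\lambda)f$ lies in $V_N$, and $f-g=\sum_{j\ge0}f_j$, where
\[
f_j=(2^j\lambda)^{-s}\chi_j\big(\sqrt{-\Delta}/(2^j\lambda)\big)u,\qquad\chi_j(v):=\zeta(v)\big(v^2+(2^j\lambda)^{-2}\big)^{-s/2}.
\]
The function $\chi_j$ is supported in $[1,4]$, so $\|\chi_j\|_{C^{m_0}}\le Cs^{m_0}$. By \eqref{eq:kernel} and H\"older's inequality,
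\[
|f_j(y)|^p\le\big(Cs^{m_0}(2^j\lambda)^{-s}\big)^p\,2^{jd}\int_M\lambda^dw_\lambda(y,z)|u(z)|^p\dd z .
\]
Put $h^\sharp(x):=\sup_y|h(y)|w_\lambda(x,y)$. Since $w_\lambda(x,y)^pw_\lambda(y,z)\le w_\lambda(x,z)$, the same bound holds for $f_j^\sharp(x)^p$, with $x$ in place of $y$. Integrating gives $\|f_j^\sharp\|_p\le Cs^{m_0}2^{-j(s-d/p)}\lambda^{-s}$. For $s\ge d+1$, we can sum over $j$ and obtain
\[
\|(f-g)^\sharp\|_p\le Cs^{m_0}\lambda^{-s}.
\]
As $\lambda\asymp n^{1/d}$, we have $h_n^*\le Ch^\sharp$. So \eqref{eq:A} yields $|f-Af|\le C\Lambda\,(f-g)^\sharp$. With $1/r=1/q-1/p$, it follows that
\[
\|f-Af\|_q\le C\|\Lambda\|_r\,s^{m_0}\lambda^{-s}\le C\big((1-\eps)\lambda_n\big)^{-s}.
\]

\subsection{The lower bound}

Suppose that $n$ linear functionals vanish at $f\ne0$. No algorithm based on them can distinguish $f$ from $-f$, so its worst case error on the unit ball of $F$ is at least $\|f\|_1/\|f\|_F$.

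Choose $\eta>0$ such that $N:=\lceil(1+\eta)n\rceil$ satisfies $(1+\lambda_N^2)^{1/2}\le(1+\eps)\lambda_n$ for large $n$. The common kernel $W$ of the functionals in $V_N$ has dimension at least $\eta n$. Let $f$ be a standard Gaussian vector in $W\subset L_2(M)$. The variance $\E f(x)^2$ is at most $Cn$ by \eqref{eq:weyl}, and its integral is $\dim W$. Hence
\[
\E\|f\|_1=\sqrt{2/\pi}\int_M(\E f(x)^2)^{1/2}\dd x\ge c\sqrt n .
\]
Similarly, $(I-\Delta)^{s/2}f(x)$ is Gaussian with variance at most $Cn((1+\eps)\lambda_n)^{2s}$. Thus $\E\|f\|_{H^s_p}\le C\sqrt n\,((1+\eps)\lambda_n)^s$. So some nonzero $f\in W$ satisfies
\[
\|f\|_1\ge c\,((1+\eps)\lambda_n)^{-s}\|f\|_{H^s_p}.
\]

This proves the first display of Theorem~\ref{thm:sobolev}, whose middle inequality is trivial. Since $\lambda_{\lfloor(1-\eps)n\rfloor}\sim(1-\eps)^{1/d}\lambda_n$, the second display follows by applying the first with a sufficiently small parameter in place of $\eps$. \qed

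\begin{proof}[Proof of Corollary~\ref{cor:analytic}]
By \eqref{eq:weyl} and the Cauchy--Schwarz inequality, every $f$ in the unit ball of $G$ satisfies
\[
E_N(f)\le C\Big(\sum_{k>N}ke^{-2a\lambda_k^\beta}\Big)^{1/2}=\exp\big(-(1+o(1))\,a\lambda_N^\beta\big).
\]
By \eqref{eq:lsq}, we have $\|f-L_Nf\|_\infty\le(1+\sqrt n\sup\Lambda)E_N(f)$. The factor grows at most polynomially, which gives the claim on least squares. Letting $\eps\to0$ along a sequence gives the upper bound on $e^{\rm lin}(P_n,G,L_q)$.

Conversely, any $n$ functionals vanish at some $f\in V_{n+1}$ with $\|f\|_2=1$. Then $\|f\|_G\le\exp(a\lambda_{n+1}^\beta)$ and, by \eqref{eq:weyl}, $\|f\|_1\ge1/\|f\|_\infty\ge cn^{-1/2}$.
\end{proof}

\subsection{Lattices}

Let $M=\T^d$. The dual $\mathcal L^\perp\subset\Z^d$ of a lattice $\mathcal L$ consists of the frequencies $h$ with $e_h=1$ on $\mathcal L$. It has determinant $\#\mathcal L$, and every sublattice of $\Z^d$ of finite index arises in this way.

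\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
(a) A shortest nonzero vector $h\in\mathcal L^\perp$ satisfies
\[
\omega_d(|h|/2)^d\le\theta_d\,\#\mathcal L\le(1-\eps)n .
\]
Choose $k\in\Z^d$ with $|k-h/2|\le\sqrt d/2$. The function $e_k-e_{k-h}$ vanishes on $\mathcal L$ and has $L_1$-norm $4/\pi$. Its two frequencies have length at most $(|h|+\sqrt d)/2$. Using its real or imaginary part and \eqref{eq:weyl}, we get
\[
e(\mathcal L,H^s_2,L_q)\ge c\,\big(((1-\eps)^{1/d}+o(1))\lambda_n\big)^{-s},
\]
with $o(1)$ independent of $s$ and $\mathcal L$. Now (a) follows from Theorem~\ref{thm:sobolev}.

\smallskip

(b) Scale a densest lattice of $\R^d$ to determinant $(1+\eps/2)n/(2^d\theta_d)$, and round a fixed basis to integer vectors. For large $n$, this gives the dual of a lattice $\mathcal L$ of admissible size. Its minimal length $l$ satisfies $2\pi l\sim(1+\eps/2)^{1/d}\lambda_n$. At most $(2r+1)^d$ dual vectors have length at most $rl$. So for $s\ge d+1$, the equal weight rule gives
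\[
e(\mathcal L,H^s_2,{\rm INT})^2\le\sum_{h\in\mathcal L^\perp\setminus\{0\}}(2\pi|h|)^{-2s}\le C(2\pi l)^{-2s}.
\]
It therefore suffices to prove the following for every $\eta\in(0,1/2)$. Almost surely, for all large $n$ and all $s\ge d+1$,
\begin{equation}\label{eq:intlower}
e(P_n,H^s_2,{\rm INT})\ge c\,\big((1+\eta)^3\lambda_n\big)^{-s}.
\end{equation}

Put $\kappa:=\eta^d/4$ and define $r$ by $\omega_dr^d=(1+2\kappa)n$. Let $\Gamma_1$ be the set of $k\in\Z^d$ with $|k|\le\eta r$, and $\Gamma_0$ the set of those with $\eta r<|k|\le r$. For large $n$,
\[
\#\Gamma_0\le(1-\kappa)^2n,\qquad\#\Gamma_1\le n,\qquad(1+\kappa)n\le\#\Gamma_0+\#\Gamma_1\le2n .
\]
Consider the quadratic form $n^{-1}\sum_j|f(X_j)|^2$ on the two subspaces of $L_2(\T^d)$ with frequencies in $\Gamma_0$ and in $\Gamma_1$.

On the first subspace, apply Lemma~\ref{lem:few} after dilation by $R=n^{1/d}$, using a Poisson process of intensity $1-\kappa$ inside the sample. Except with probability $e^{-cn}$, the form has at most $\kappa n/4$ eigenvalues below a constant $1/t$. On the second subspace, its trace is $\#\Gamma_1\le n$. So it has at most $\kappa n/4$ eigenvalues above $4/\kappa$.

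Let $W$ be the space of all $f=f_0+f_1$ that vanish on $P_n$, where $f_i$ has frequencies in $\Gamma_i$ and is orthogonal to the exceptional eigenvectors. Then $\dim W\ge\kappa n/2$. For $f\in W$,
\[
\|f_0\|_2^2\le\frac tn\sum_j|f_0(X_j)|^2=\frac tn\sum_j|f_1(X_j)|^2\le\frac{4t}\kappa\|f_1\|_2^2 .
\]
Let $f$ be a standard complex Gaussian vector in $W$, and put $g:=\operatorname{Re}(f\overline{f_1})$. Then
\[
\E\int g=\E\|f_1\|_2^2\ge c\,\E\|f\|_2^2\ge cn .
\]
Both $f(x)$ and $f_1(x)$ have variance at most $2n$, so $\E\|g\|_2\le Cn$. Hence some nonzero realization satisfies $\int g\ge c\|g\|_2$.

This function vanishes on $P_n$, and its frequencies have length at most $(1+\eta)r$. By \eqref{eq:weyl}, we have $\|g\|_{H^s_2}\le((1+\eta)^3\lambda_n)^s\|g\|_2$ for large $n$. The Borel--Cantelli lemma now gives \eqref{eq:intlower}.
\end{proof}

\end{document}
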